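\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prp}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand\p{\partial}
\newcommand\ol{\overline}
\newcommand\ka{\kappa}
\newcommand\la{\lambda}
\newcommand\ga{\gamma}
\newcommand\om{\omega}
\newcommand\ep{\varepsilon}
\newcommand\de{\delta}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\Pb{\mathbf P}
\newcommand\Qb{\mathbf Q}
\newcommand\Dc{\mathcal D}
\newcommand\Fc{\mathcal F}

\begin{document}

\title{Random walks of maximal entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the case of equality in the fundamental inequality $h\le\ell v$ between entropy, rate of escape and growth for groups that act properly with a contracting element. Assuming only a finite first moment, we prove that a random walk has maximal entropy if and only if its harmonic measure belongs to the Patterson--Sullivan class, and that the harmonic geodesic current always exists. Both facts are new already for hyperbolic groups, where the second one disproves a conjecture of Forghani and Kaimanovich. We then show that, for a word distance with a contracting element and a step distribution with a finite exponential moment of order $2v$, equality is possible only on virtually free groups. This applies to all word distances on all relatively hyperbolic groups.
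\end{abstract}

\maketitle

\section*{Introduction}

\textbf{\S 1. The fundamental inequality.} Let $G$ be a countable group with a left-invariant distance of finite exponential growth rate $v$, and let $\mu$ be a probability measure on $G$ with a finite first moment $|\mu|=\sum\mu(g)|g|$. \emph{All step distributions in this paper are \textsf{non-degenerate}}, that is, their supports generate $G$ as a semigroup. After $n$ steps the random walk $(G,\mu)$ is spread over about $e^{hn}$ points at distance about $\ell n$ from the identity, where $h$ is the \textsf{asymptotic entropy} and $\ell$ is the \textsf{rate of escape}. Hence
$$
h\le \ell v \;.
$$
This is the \textsf{fundamental inequality} of \textsc{Guivarc'h} \cite{Gui}. The problem of understanding the case of equality was put forward by \textsc{Vershik} \cite{Ver}. If $h=\ell v>0$, then $\mu$ is said to have \textsf{maximal entropy}.

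\medskip

\textbf{\S 2. Filling measures and geodesic currents.} On the boundary $\p G$ of a hyperbolic group there are two natural measure classes: that of the \textsf{harmonic measure} $\nu$ of the walk, and the \textsf{conformal} (Patterson--Sullivan) class of the distance. Following \textsc{Forghani -- Kaimanovich} \cite{FK}, we call $\mu$ \textsf{filling} if they coincide. The dimension of $\nu$ is $h/\ell$ (see \textsc{Tanaka} \cite{Tan}), so that filling measures have maximal entropy.

The converse is an analogue of \textsc{Ledrappier}'s theorem on Brownian motion \cite{Led}. It was proved for finitely supported symmetric measures by \textsc{Blach\`ere -- Ha\"{\i}ssinsky -- Mathieu} \cite{BHM}, and for measures with finite superexponential moments by \textsc{Gou\"ezel -- Math\'eus -- Maucourant} \cite{GMM}. Under the latter assumption it was extended to geometrically finite manifolds by \textsc{Gekhtman -- Tiozzo} \cite{GT}, and to relatively hyperbolic groups by \textsc{Dussaule -- Gekhtman} \cite{DG}. All these results rest on Ancona's inequalities for the Green function, which may fail when the tails are heavier, see \textsc{Gou\"ezel} \cite{Gou}. The same inequalities are used to produce the \textsf{harmonic geodesic current}. This is an invariant Radon measure on $\p^2G=\p G\times\p G\setminus\operatorname{diag}$ equivalent to $\check\nu\times\nu$, where $\check\nu$ is the harmonic measure of the \textsf{reflected} step distribution $\check\mu(g)=\mu(g^{-1})$.

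The following three questions about measures with just a finite first moment on a hyperbolic group are raised in \cite[Introduction, \S 4]{FK}.

\medskip

\noindent\textbf{Question A.} Is every maximal entropy measure filling?

\smallskip

\noindent\textbf{Question B.} If $\mu$ is filling, must $\check\mu$ be filling?

\smallskip

\noindent\textbf{Question C.} Does the harmonic geodesic current always exist?

\medskip

Negative answers are anticipated there, and for Question C a negative answer is stated as a conjecture. We will see that all three answers are positive.

\medskip

\textbf{\S 3. Word distances.} For word distances Vershik's problem becomes a question about the structure of the group.

\medskip

\noindent\textbf{Question D.} Which finitely generated groups carry a finitely supported measure of maximal entropy with respect to a word distance?

\medskip

Free groups do, and so does the modular group, on which there are whole families of such measures \cite{FK}. By \cite[Theorem 1.5]{GMM}, a hyperbolic group with this property is virtually free, and finite support can be relaxed here to finite superexponential moments. In \cite{DG} equality is excluded for certain relatively hyperbolic groups, for instance those with a virtually abelian parabolic subgroup of rank at least~2.

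There is no such statement for all groups. On the product of two free groups, with the maximum of the two word distances, the product of two lazy simple random walks has maximal entropy. A ``rank one'' assumption is therefore needed.

\medskip

\textbf{\S 4. Contracting elements.} Let $G$ act properly by isometries on a proper geodesic space $(X,d)$ with a base point $o$, and put $|g|=d(o,go)$. An element $g_0\in G$ is \textsf{contracting} if $n\mapsto g_0^no$ is a quasi-isometric embedding of $\ZZ$, and the balls disjoint from this orbit have uniformly bounded nearest point projections to it. \emph{We assume throughout that $G$ contains a contracting element, is not virtually cyclic, and has a finite growth rate $v$.}

Contracting elements are present in non-elementary actions on hyperbolic spaces, in actions on CAT(0) spaces with a rank one element \cite{BF}, and in the actions of mapping class groups on Teichm\"uller spaces \cite{Min}. They are also present in all Cayley graphs of groups hyperbolic relative to proper subgroups, in the standard Cayley graphs of right-angled Artin groups that are not direct products, and in many other Cayley graphs, see \textsc{Yang} \cite{Yan19} and the references therein.

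Conformal measures in this generality were studied by \textsc{Coulon} \cite{Cou} and \textsc{Yang} \cite{Yan22}. They are compared on the \textsf{reduced horofunction boundary} of $X$ (see Section~\ref{sec:horo}), which is the Gromov boundary if $X$ is hyperbolic, and the visual boundary if $X$ is CAT(0). Sample paths converge to this boundary, so that the notion of a filling measure retains its meaning.

\medskip

\textbf{\S 5. The main result and further questions.}

\medskip

\noindent\textbf{Main Theorem.} Let $G$ and $X$ be as in \S\textbf{4}, and let $\mu$ be a non-degenerate probability measure on $G$ with a finite first moment.

\smallskip

(I) If $h=\ell v$, then the harmonic measures of $\mu$ and of $\check\mu$ are both equivalent to every conformal measure of dimension $v$. If $h<\ell v$, then they are both singular to every such measure.

\smallskip

(II) The product of the Poisson boundaries of $\check\mu$ and $\mu$ carries an equivalent $\sigma$-finite invariant measure. If $X$ is hyperbolic, then its image in $\p^2X$ is a Radon measure, so that the harmonic geodesic current exists.

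\smallskip

(III) Suppose that $X$ is a Cayley graph of $G$ and $\sum\mu(g)e^{2v|g|}<\infty$. If $h=\ell v$, then $G$ is virtually free.

\medskip

Parts (I) and (II) answer Questions A--C. By (I), all maximal entropy walks on $G$ share one harmonic measure class, as in Parry's uniqueness theorem. It also follows that, in a hyperbolic space, singularity of the harmonic measure always comes with a drop of its dimension. For example, \textsc{Gadre -- Maher -- Tiozzo} \cite{GMT} proved singularity for the walks with a finite first word moment on non-uniform Fuchsian lattices, and therefore the harmonic measures of all these walks have dimension less than 1.

Part (III) answers Question D in the presence of a contracting element. In particular, \emph{on a relatively hyperbolic group that is not virtually free, the fundamental inequality is strict for every word distance and every finitely supported measure}, whatever the parabolic subgroups are. For hyperbolic groups it replaces the superexponential moments of \cite{GMM} with a single explicit exponential moment.

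The proof of (III) uses that word distances are integer valued. It says nothing about the singularity conjecture for Riemannian distances, on which see the recent work of \textsc{B\'enard} \cite{Ben}, \textsc{Kosenko -- Tiozzo} \cite{KT}, and \textsc{Bogachev} \cite{Bog}. We also leave open the following.

\medskip

\noindent\textbf{Question E.} Does (III) hold for all word distances on all finitely generated acylindrically hyperbolic groups? What is the optimal order of the exponential moment?

\medskip

\textbf{\S 6. The argument.} The bilateral sample paths, taken up to a time shift, carry an invariant measure, and its image under the map to the pair of endpoints is the natural candidate for the harmonic current. This construction goes back to \textsc{Kaimanovich} \cite{Kai90,Kai94}, also see \textsc{Kupffer -- Mj -- Mukherjee} \cite{KMM}. The usual way to show that the image is locally finite is to estimate its density, the \textsf{Na\"{\i}m kernel}, pointwise. We bound its mass instead. One step of the walk passes on average only about $|\mu|$ points of the limit geodesic, which gives (II).

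The conditional measures of the current transform by exact scalar factors, and this replaces Ancona's inequalities in the proof of (I). A covering argument shows that the difference between $v$ times the Busemann cocycle and the logarithmic Radon--Nikodym cocycle is bounded below along a sequence of return times. Its mean is $\ell v-h$. If the mean vanishes, then the infimum construction familiar from ergodic optimization makes the difference a coboundary, and absolute continuity follows.

In (III) we keep the idea of \cite{GMM} that the integer values of a word distance conflict with the continuous nature of potential theory. However, there is now neither a connected boundary nor a known Martin boundary to work with. We show instead that a certain positive pairing of harmonic functions takes values in a discrete set. Combined with the strong maximum principle, this forces Manning's bottleneck property on the Cayley graph.

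\medskip

\textbf{\S 7. Organization of the paper.} In Section~\ref{sec:1} we collect the geometric background and construct the current (Theorem~\ref{thm:cur}), which is part (II). Part (I) is proved in Section~\ref{sec:2} (Theorems~\ref{thm:ac} and~\ref{thm:sing}), and part (III) in Section~\ref{sec:3} (Theorem~\ref{thm:free}).

\section{Contracting elements and the harmonic current} \label{sec:1}

\subsection{Projection to an axis}

The orbit of a contracting element $g_0$ lies at a finite Hausdorff distance from a contracting geodesic line $\ga:\RR\to X$. The choice of the base point is immaterial, and we take $o=\ga(0)$. In a Cayley graph we conjugate $g_0$ so that $o=e$. We put $|x|=d(o,x)$, and write $g$ for the point $go$ when no confusion can arise. For each $x\in X$ choose $t(x)\in\RR$ such that $\ga(t(x))$ is a point of $\ga$ nearest to $x$.

\begin{lem} \label{lem:geo}
There is $\ka>0$ with the following properties.

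{\rm (a)} $d(x,\ga(s))\ge d(x,\ga)+|s-t(x)|-\ka$ for all $x\in X$ and $s\in\RR$.

{\rm (b)} If $t(x)+\ka\le s\le t(z)-\ka$, then every geodesic $[x,z]$ passes within distance $\ka$ of $\ga(s)$.

{\rm (c)} For every $L$ there is a finite set $E\subset G$ such that for any $x,x'\in X$ one can find $a,a'\in E$ with $t(a^{-1}x)\ge L$, $t(a^{-1}x')\ge L$, and $t(a'^{-1}x)\le -L$.
\end{lem}

\begin{proof}
Properties (a) and (b) are standard reformulations of contraction, see \cite{BF} and \cite[Section 2]{Cou}. The element $g_0$ lies in a maximal virtually cyclic subgroup, which has infinite index, and the translates of $\ga$ by elements of different cosets have bounded projections to one another \cite{BBF,Yan19}. Take $a_1,a_2,a_3$ from three different cosets. If $|t(a_i^{-1}x)|$ and $|t(a_j^{-1}x)|$ were both very large, then by (b) a long initial part of $[o,x]$ would stay close to both $a_i\ga$ and $a_j\ga$. Hence there is $C$ such that, for every $x$, we have $|t(a_i^{-1}x)|\le C$ for at least two of the three indices. Any two points share such an index, and $E=\{a_ig_0^{\pm k}\}$ with a large $k$ is as required.
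\end{proof}

We record two consequences. By (a),
\begin{equation} \label{eq:same}
t(x),t(z)\le -u\le 0 \quad\Longrightarrow\quad d(x,z)\le |x|+|z|-2u+2\ka \;.
\end{equation}
By (b) applied to the geodesic $[g^{-1}o,g^{-1}x]$,
\begin{equation} \label{eq:far}
t(g^{-1}o)\le -u\le-\ka,\;\; |g|>|x|+u \quad\Longrightarrow\quad t(g^{-1}x)<-u+2\ka \;.
\end{equation}

\subsection{Horofunctions and conformal measures} \label{sec:horo}

Identify $z\in X$ with the function $d(\cdot,z)-|z|$. The closure $\ol X$ of $X$ under pointwise convergence is compact, and the elements of $\p_hX=\ol X\setminus X$ are \textsf{horofunctions}. They are unbounded below. The group acts by $g\eta(x)=\eta(g^{-1}x)-\eta(g^{-1}o)$. Two horofunctions are \textsf{equivalent} if their difference is bounded, and the \textsf{reduced boundary} is the set of equivalence classes. A set is \textsf{saturated} if it is a union of classes. \emph{Measures on the reduced boundary are compared on the saturated universally measurable subsets of $\p_hX$.}

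A probability measure $\la$ on $\p_hX$ is \textsf{conformal} (of dimension $v$) if $dg\la/d\la(\eta)=e^{-v\eta(g)}$ for all $g\in G$. Such measures exist by Patterson's construction, see \cite{Cou}. For any Borel set $F\subset\ol X$
\begin{equation} \label{eq:conf}
\la(gF)=\int_F e^{-v\eta(g^{-1})}\,d\la(\eta)\;\ge\; e^{-v|g|}\la(F) \;.
\end{equation}

Define the \textsf{shadow} of $g\in G$ as
$$
S(g)=g\,\ol{\{t\ge0\}}\subset\ol X \;.
$$
By Lemma~\ref{lem:geo}(c), finitely many translates of $S(e)$ cover $\ol X$, so that $\la(S(e))>0$.

By Lemma~\ref{lem:geo}(a), the difference $d(x,\ga(-2\ka))-d(x,\ga(0))$ is at least $\ka$ when $t(x)\ge0$, and at most $-\ka$ when $t(x)\le-2\ka$. Therefore,
\begin{equation} \label{eq:disj}
\ol{\{t\ge0\}}\cap\ol{\{t\le-2\ka\}}=\varnothing \;.
\end{equation}

\subsection{Sample paths}

Let $(\Omega,\Pb)=(G^\ZZ,\mu^\ZZ)$ be the space of increments $\om=(\om_n)$, with the shift $T$. Define the bilateral path by $x_0=e$ and $x_n=x_{n-1}\om_n$. Its two halves $(x_n)_{n\ge0}$ and $(x_{-n})_{n\ge0}$ are independent random walks with the step distributions $\mu$ and $\check\mu$.

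Denote their \textsf{Poisson boundaries} by $(B,\nu)$ and $(\check B,\check\nu)$, and the \textsf{ends} of the path by $\xi_+\in B$ and $\xi_-\in\check B$. Then $\xi_\pm\circ T^n=x_n^{-1}\xi_\pm$. By the definition of the Poisson boundary, every shift invariant measurable function of a unilateral path (with an arbitrary starting point) is a function of its end. Put
$$
K(g,\xi)=\frac{dg\nu}{d\nu}(\xi)\;,\qquad \check K(g,\zeta)=\frac{dg\check\nu}{d\check\nu}(\zeta) \;.
$$

We use the following classical facts, see \textsc{Kaimanovich -- Vershik} \cite{KV}. The function $\log K(x_1,\xi_+)$ is integrable with mean $h$. Almost surely $|x_n|/n\to\ell$ and $-\frac1n\log\mu^{*n}(x_n)\to h$. The measures $\mu$ and $\check\mu$ have the same $h$ and $\ell$. Since $G$ is non-amenable, $h$, $\ell$ and $v$ are positive.

\begin{lem} \label{lem:conv}
After increasing $\ka$, almost surely the sequence $t(x_n)$, $n\ge0$, is bounded, and any two of its limit values differ by at most $\ka$.
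\end{lem}

\begin{proof}
By \textsc{Bestvina -- Bromberg -- Fujiwara} \cite[Theorems A, B, H]{BBF}, the translates of the axis of $g_0$ can be assembled into a quasi-tree $Y$ with a non-elementary action of $G$. Up to a bounded error, the projection in $Y$ of an orbit point $gy$ to this axis is given by $t(g)$. By \textsc{Maher -- Tiozzo} \cite[Theorem 1.1]{MT}, the sequence $x_ny$ converges almost surely to a point of $\p Y$, whose law has no atoms. This point is therefore not an endpoint of the axis, and the claim follows from the hyperbolicity of $Y$.
\end{proof}

We can now extend $t$ to $B$ by putting $t(\xi_+)=\limsup_n t(x_n)$, and in the same way to $\check B$. By Lemma~\ref{lem:geo}(c) and quasi-invariance, $t$ takes arbitrarily large values of either sign with positive probability on both boundaries. Hence for a sufficiently large $N$ the event
$$
\Omega_0=\{\, t(x_{-m})\le-20\ka \;\text{ and }\; t(x_m)\ge20\ka \;\text{ for all } m\ge N \,\}
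$$
has positive probability. We call $n\ge N$ a \textsf{gate time} if $T^n\om\in\Omega_0$. Almost surely there are infinitely many gate times.

Let $\Phi(\xi_+)\subset\p_hX$ be the set of accumulation points of $x_n$ as $n\to\infty$. It depends on $\xi_+$ measurably and equivariantly. If $n$ is a gate time, then $[o,x_m]$ passes within $\ka$ of $x_n$ for all large $m$, so that
\begin{equation} \label{eq:gate}
-|x_n|\le\eta(x_n)\le-|x_n|+2\ka \qquad\forall\,\eta\in\Phi(\xi_+) \;.
\end{equation}

\begin{lem} \label{lem:shrink}
Almost surely, if $\eta_n\in S(x_n)$ and $n\to\infty$ through gate times, then every accumulation point of $\eta_n$ is a horofunction equivalent to all points of $\Phi(\xi_+)$.
\end{lem}

\begin{proof}
Fix $x\in X$. By \eqref{eq:far}, $t(x_n^{-1}x)<-18\ka$ for all large gate times $n$. If $t(x_n^{-1}z)\ge0$, then both $[x,z]$ and $[o,z]$ pass within $2\ka$ of $x_n$. Thus $\eta(x)$ is within $4\ka$ of $d(x,x_n)-|x_n|$ for every $\eta\in S(x_n)$. As $\Phi(\xi_+)\subset S(x_n)$, the functions in question differ by at most $8\ka$ at $x$.
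\end{proof}

In particular, $\Phi(\xi_+)$ lies in a single class. The \textsf{harmonic measure} of a saturated set $Z$ is the probability that $\Phi(\xi_+)\subset Z$.

The action of $G$ on $B$ is amenable by \textsc{Zimmer} \cite{Zim}, so that there is a measurable equivariant family of probability measures $\sigma_\xi$ on the compact sets $\Phi(\xi)$. It determines the \textsf{Busemann cocycle}
$$
b(g,\xi)=-\int\eta(g)\,d\sigma_\xi(\eta)\;,\qquad b(gg',\xi)=b(g,\xi)+b(g',g^{-1}\xi)\;,
$$
which is 1-Lipschitz in $g$. The values $b(x_n,\xi_+)$ are the Birkhoff sums of $b(x_1,\xi_+)$, and by \eqref{eq:gate} the mean of this function is $\ell$. The cocycle $\check b$ on $G\times\check B$ is defined in the same way.

\begin{rem}
If $G$ is a hyperbolic group endowed with a left-invariant hyperbolic distance quasi-isometric to a word one, then $G$ is roughly geodesic \cite{BHM}. Lemmas~\ref{lem:geo} and~\ref{lem:conv} then hold for $X=G$ with rough geodesics, and the proofs of (I) and (II) change only in the values of the constants.
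\end{rem}

\subsection{The current}

Let $\Qb=\sum_{g}g\Pb$ be the $\sigma$-finite measure on the space of bilateral paths $(y_n)=(gx_n)$ with an arbitrary position at time 0. It is preserved by $G$ and by the time shift. The map from a path to its pair of ends $(\zeta,\xi)\in\check B\times B$ is shift invariant and $G$-equivariant. Since $b(y_n,\xi)\to\pm\infty$ as $n\to\pm\infty$, the set
$$
\Dc=\{\, b(y_0,\xi)>0 \;\text{ and }\; b(y_n,\xi)\le0 \;\text{ for all } n<0 \,\}
$$
is a fundamental domain of the shift. The \textsf{harmonic current} $J$ is the image of $\Qb|_\Dc$ in $\check B\times B$.

The measure $J$ does not depend on the choice of a fundamental domain, and therefore it is $G$-invariant. Its null sets are those of $\sum_g g\check\nu\times g\nu$, that is, those of $\check\nu\times\nu$. The issue is whether it takes any finite non-zero values.

We call a measurable set $A\subset\check B\times B$ \textsf{$R$-narrow} if, for almost every path $(y_n)$ with ends in $A$ and all sufficiently large $m$ and $n$, every geodesic $[y_{-m},y_n]$ passes within $R$ of $o$.

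\begin{thm} \label{thm:cur}
If $A$ is $R$-narrow, then
$$
J(A)\le(1+|\mu|)\cdot\#\{g:|g|\le6R+1\} \;.
$$
Consequently, $J=\Theta\cdot(\check\nu\times\nu)$ with $0<\Theta<\infty$ almost everywhere. If $X$ is hyperbolic, then the image of $J$ in $\p^2X$ is a Radon measure.
\end{thm}

\begin{proof}
Put $W(\om)=\{y\in G: (y^{-1}\xi_-,y^{-1}\xi_+)\in A\}$. Let $y,y'\in W(\om)$, and fix a large $m$. For all large $n$ both points are within $R$ of a geodesic $[x_{-m},x_n]$. Hence the number $\theta=d(x_{-m},y')-d(x_{-m},y)$ satisfies $|\theta|\ge d(y,y')-4R$, and $d(y,x_n)-d(y',x_n)$ is within $2R$ of $\theta$. Letting $n\to\infty$ we obtain
$$
d(y,y')\le|b(y,\xi_+)-b(y',\xi_+)|+6R \;.
$$
Thus, for any interval of length 1, the number of $y\in W(\om)$ with $b(y,\xi_+)$ in this interval is at most $\#\{g:|g|\le6R+1\}$.

By the cocycle identity, $b(y^{-1}x_n,y^{-1}\xi_+)=b(x_n,\xi_+)-b(y,\xi_+)$. So if the path $(y^{-1}x_n)$ belongs to $\Dc$, then $b(x_{-1},\xi_+)\le b(y,\xi_+)<0$. Summing over the starting points $y^{-1}$ gives
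$$
J(A)\le\int\#\bigl\{y\in W(\om): -|\om_0|\le b(y,\xi_+)<0\bigr\}\,d\Pb(\om) \;,
$$
and the inequality follows.

By Lemmas~\ref{lem:geo}(b) and~\ref{lem:conv}, the set
\begin{equation} \label{eq:A0}
A_0=\{(\zeta,\xi): t(\zeta)\le-20\ka,\; t(\xi)\ge-12\ka\}
\end{equation}
is $17\ka$-narrow. Its translates cover almost all of $\check B\times B$, because $(\xi_-,\xi_+)\in x_nA_0$ at gate times. Hence $\Theta<\infty$. Finally, if $X$ is hyperbolic, then the preimage of a compact subset of $\p^2X$ is $R$-narrow for some $R$.
\end{proof}

The invariance of $J$ means that almost everywhere
\begin{equation} \label{eq:naim}
\Theta(\zeta,\xi)=\check K(g,\zeta)\,K(g,\xi)\,\Theta(g^{-1}\zeta,g^{-1}\xi) \;.
\end{equation}
Therefore, the measures $J_\zeta=\Theta(\zeta,\cdot)\,\nu$ on $B$, all of them equivalent to $\nu$, satisfy
\begin{equation} \label{eq:scale}
J_\zeta(gF)=\check K(g,\zeta)\,J_{g^{-1}\zeta}(F) \;.
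\end{equation}

\section{Maximal entropy and conformal measures} \label{sec:2}

\subsection{A covering lemma}

Fix a conformal measure $\la$, and put $c_\la=1/\la(S(e))$. We say that $g\in G$ is \textsf{marked} if $t(g^{-1}o)\le-20\ka$, and that $\xi\in B$ \textsf{passes through} $g$ if $t(g^{-1}\xi)\ge2\ka$. At a gate time $n$ the element $x_n$ is marked, and $\xi_+$ passes through it. Define the \textsf{large shadow}
$$
S^*(g)=\{\xi\in B: t(g^{-1}\xi)\ge-12\ka\}=gS^*(e) \;.
$$

\begin{lem} \label{lem:cover}
Let $m$ be a measure on $B$, let $r>0$, and let $\Fc$ be a set of marked elements such that $m(S^*(g))\le re^{-v|g|}$ for all $g\in\Fc$. Then
$$
m\{\xi: \xi \text{ passes through some } g\in\Fc\}\le r\,c_\la\,\la\Bigl(\bigcup_{g\in\Fc}S(g)\Bigr) \;.
$$
\end{lem}

\begin{proof}
We claim that if $g,g'$ are marked, $|g|\le|g'|$, and $S(g)\cap S(g')\ne\varnothing$, then every $\xi$ passing through $g'$ lies in $S^*(g)$.

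By \eqref{eq:disj} there is $x\in X$ with $t(g'^{-1}x)\ge0$ and $t(g^{-1}x)>-2\ka$. A geodesic $[o,x]$ passes within $4\ka$ of both $g$ and $g'$, whence $d(g,g')\le|g'|-|g|+16\ka$. Now let $t(g'^{-1}z)\ge0$. Then $[o,z]$ passes within $2\ka$ of $g'$, and
$$
|z|\ge|g'|+d(g',z)-4\ka\ge|g|+d(g,z)-20\ka \;.
$$
By \eqref{eq:same}, applied to $g^{-1}o$ and $g^{-1}z$ with $u=12\ka$, this is possible only if $t(g^{-1}z)>-12\ka$. Taking for $z$ the points of a sample path with the end $\xi$ proves the claim.

Enumerate $\Fc$ by non-decreasing length, and keep an element whenever its shadow is disjoint from the shadows of the elements already kept. By the claim, the large shadows of the kept elements cover the set in question. By \eqref{eq:conf}, $m(S^*(g))\le r\,c_\la\,\la(S(g))$, and it remains to sum over the kept elements.
\end{proof}

\subsection{Cohomology of the Radon--Nikodym cocycle}

Consider the cocycle
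$$
\de(g,\xi)=v\,b(g,\xi)-\log K(g,\xi)\;,\qquad \de_n(\om)=\de(x_n,\xi_+) \;.
$$
The functions $\de_n$ are the Birkhoff sums of $\de_1$, whose mean is $\ell v-h$.

Since the set \eqref{eq:A0} has finite $J$-measure, $M(\zeta)=J_\zeta(S^*(e))$ is finite for almost all $\zeta$ with $t(\zeta)\le-20\ka$. Choose $C_1$ such that the set
$$
\Omega_1=\{\om\in\Omega_0: M(\xi_-)\le C_1\Theta(\xi_-,\xi_+)\}
$$
has positive probability. We call a gate time $n$ \textsf{good} if $T^n\om\in\Omega_1$. By \eqref{eq:scale} and \eqref{eq:naim},
$$
J_{\xi_-}(S^*(x_n))=\frac{\Theta(\xi_-,\xi_+)}{K(x_n,\xi_+)}\cdot\frac{M(x_n^{-1}\xi_-)}{\Theta(x_n^{-1}\xi_-,x_n^{-1}\xi_+)} \;.
$$
In view of \eqref{eq:gate}, at all good times
\begin{equation} \label{eq:key}
J_{\xi_-}(S^*(x_n))\le C_1e^{2\ka v}\,\Theta(\xi_-,\xi_+)\;e^{\de_n}\,e^{-v|x_n|} \;.
\end{equation}

\begin{prp} \label{prp:cob}
If $h=\ell v$, then there is a measurable function $u:B\to\RR$ such that $\de(g,\xi)=u(\xi)-u(g^{-1}\xi)$ for all $g\in G$ and almost all $\xi$.
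\end{prp}

\begin{proof}
(I) \emph{A lower bound.} Given $\zeta$ and $\ep>0$, apply Lemma~\ref{lem:cover} to the measure $J_\zeta$ and to the set of all marked $g$ with $J_\zeta(S^*(g))\le\ep e^{-v|g|}$. The points that pass through such an element form a set of $J_\zeta$-measure at most $\ep c_\la$. Let $\ep\to0$ and use Fubini's theorem. We obtain that almost surely $J_{\xi_-}(S^*(x_n))\,e^{v|x_n|}$ is bounded away from zero along gate times. By \eqref{eq:key}, the function
$$
U(\om)=\inf\{\de_n(\om): n\ge1,\; T^n\om\in\Omega_1\}
$$
is almost surely finite.

\smallskip

(II) \emph{A coboundary on $\Omega$.} By the definition of $U$, the function $\de_1+U\circ T-U$ is non-negative. Its Birkhoff averages $(\de_n+U\circ T^n-U)/n$ tend in probability to $\ell v-h=0$. By the ergodic theorem it vanishes almost surely, so that
$$
\de_n=U-U\circ T^n \;.
$$

(III) \emph{Descent to $B$.} The function $\de_n$ depends only on the increments $(\om_k)_{k\ge1}$. Since $U$ can be approximated by functions of finitely many coordinates, $U\circ T^n$ is for large $n$ close in probability to a function of these increments. Hence $U=\de_n+U\circ T^n$ is itself, mod 0, a function of $(\om_k)_{k\ge1}$.

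For a unilateral path $(y_n)_{n\ge0}$ with increments $\om$ and end $\xi$, consider the quantity $U(\om)+\de(y_0,\xi)$. By (II) and the cocycle identity it is invariant under the time shift, and so it equals $u(\xi)$ for a measurable function $u$ on $B$. Taking $y_0=e$ gives $U=u(\xi_+)$. Taking $y_0=g$ then gives the claim.
\end{proof}

\subsection{Equivalence and singularity}

\begin{thm} \label{thm:ac}
If $h=\ell v$, then the harmonic measure is equivalent to $\la$ on the reduced boundary.
\end{thm}

\begin{proof}
By Proposition~\ref{prp:cob}, $\de_n=u(\xi_+)-u(x_n^{-1}\xi_+)$. By recurrence, $\de_n$ stays bounded along an infinite sequence of good times. In view of \eqref{eq:key}, almost surely there is an integer $r$ such that
\begin{equation} \label{eq:io}
J_{\xi_-}(S^*(x_n))\le re^{-v|x_n|}\quad\text{for infinitely many gate times } n \;.
\end{equation}

Let $Z$ be a saturated set with $\la(Z)=0$. Take open sets $V_j\subset\ol X$ containing $Z$ with $\la(V_j)\to0$. Denote by $\Fc_{r,j}(\zeta)$ the set of marked $g$ such that $S(g)\subset V_j$ and $J_\zeta(S^*(g))\le re^{-v|g|}$. By Lemma~\ref{lem:cover}, for each $r$ the points $\xi$ that pass through an element of $\Fc_{r,j}(\zeta)$ for every $j$ form a $J_\zeta$-null set.

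On the other hand, suppose that $\Phi(\xi_+)\subset Z$. By Lemma~\ref{lem:shrink} and compactness, for every $j$ we have $S(x_n)\subset V_j$ at all large gate times. By \eqref{eq:io}, there is $r$ such that $\xi_+$ passes through an element of $\Fc_{r,j}(\xi_-)$ for every $j$. Thus, $Z$ has harmonic measure zero.

We have shown that the harmonic measure is absolutely continuous with respect to \emph{every} conformal measure. Conversely, let $Z$ be a saturated set of harmonic measure zero. Then so is the invariant set $Z'=\bigcup_g gZ$. If $\la(Z')>0$, then the normalized restriction of $\la$ to $Z'$ is a conformal measure singular to the harmonic one, which is impossible. Hence $\la(Z)=0$.
\end{proof}

\begin{thm} \label{thm:sing}
If $h<\ell v$, then the harmonic measure is singular to $\la$ on the reduced boundary.
\end{thm}

\begin{proof}
Put $\widetilde S(g)=g\,\ol{\{t\ge-12\ka\}}$. If $g$ is marked, then $\eta(g^{-1})\ge|g|-28\ka$ for all $\eta\in\widetilde S(e)$, so that $\la(\widetilde S(g))\le e^{28\ka v}e^{-v|g|}$ by \eqref{eq:conf}.

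Choose $\ep>0$ with $h+\ep<(\ell-\ep)v$. Let $W_n$ be the set of marked $g$ with $\mu^{*n}(g)\ge e^{-(h+\ep)n}$ and $|g|\ge(\ell-\ep)n$. It has at most $e^{(h+\ep)n}$ elements. By the Borel--Cantelli lemma, the set $Z_0=\limsup_n\bigcup_{g\in W_n}\widetilde S(g)$ is $\la$-null.

Almost surely $x_n\in W_n$ at all large gate times $n$. Let $\eta'$ be equivalent to a point of $\Phi(\xi_+)$. If $\eta'\notin\widetilde S(x_n)$ for a gate time $n$, then Lemma~\ref{lem:geo}(b) gives
$$
\eta'(x_m)\ge\eta'(x_n)+d(x_n,x_m)-2\ka\to\infty\qquad(m\to\infty)\;,
$$
contrary to \eqref{eq:gate}. Hence the whole class of $\Phi(\xi_+)$ lies in $Z_0$. The union of all classes contained in $Z_0$ is a saturated coanalytic set of full harmonic measure and of zero $\la$-measure.
\end{proof}

As $\mu$ and $\check\mu$ have the same entropy and rate of escape, these two theorems prove part (I) of the Main Theorem.

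\section{Word distances} \label{sec:3}

In this section $X$ is a Cayley graph of $G$, and we assume that
\begin{equation} \label{eq:c}
h=\ell v\qquad\text{and}\qquad\sum_g\mu(g)\,e^{2v|g|}<\infty \;.
\end{equation}
We fix a set $E$ as in Lemma~\ref{lem:geo}(c) for $L=25\ka$. Applying that lemma to the points of sample paths, we see that, outside a null set, for any $\xi,\xi'\in B$ and $\zeta\in\check B$ there are $a,a'\in E$ with
\begin{equation} \label{eq:E}
t(a^{-1}\xi)\ge20\ka\;,\qquad t(a^{-1}\xi')\ge20\ka\;,\qquad t(a'^{-1}\zeta)\le-20\ka \;.
\end{equation}
The letter $C$, and the constants implicit in $\asymp$ and $O(1)$, depend only on $X$, $\mu$ and the choices made once and for all.

A function $\chi$ on $G$ is \textsf{harmonic} if $\chi(x)=\sum_g\mu(g)\chi(xg)$. By non-degeneracy, non-negative harmonic functions satisfy the \textsf{Harnack inequality} $\chi(xz)\le C^{|z|}\chi(x)$. In particular, such a function is either identically zero or everywhere positive.

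\subsection{The arithmetic of the Na\"{\i}m kernel}

\begin{lem}
The cardinality of $\Phi(\xi)$ is essentially bounded.
\end{lem}

\begin{proof}
Finitely many distinct points of $\Phi(\xi_+)$ can be told apart by their values on a finite set $F\subset G$ containing $e$. Let $n$ be a large gate time. By \eqref{eq:far} and Lemma~\ref{lem:geo}(b), all geodesics from $F$ to $x_m$ with $m$ large visit the set $F'$ of vertices within $\ka+1$ of $x_n$. Hence
$$
\eta(x)=\min_{y\in F'}\bigl(d(x,y)+\eta(y)\bigr)\qquad\forall\,x\in F,\;\eta\in\Phi(\xi_+) \;.
$$
Since $\eta(e)=0$, the restriction of $\eta$ to $F$ is determined by its restriction to $F'$ taken up to an additive constant. The latter is integer valued and 1-Lipschitz, which leaves a bounded number of possibilities.
\end{proof}

We may therefore take for $\sigma_\xi$ the uniform distribution on $\Phi(\xi)$, and do the same on $\check B$. Then $b$ and $\check b$ take values in $\frac1q\ZZ$ for some integer $q$. Put
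$$
\Lambda=\{e^{vk/q}:k\in\ZZ\} \;.
$$
By Proposition~\ref{prp:cob} there is a positive measurable function $f=e^u$ on $B$ such that
$$
\psi_\xi(x):=f(\xi)K(x,\xi)=f(x^{-1}\xi)\,e^{vb(x,\xi)} \;.
$$
The functions $\psi_\xi$ are harmonic, and
\begin{equation} \label{eq:equi}
\psi_\xi(gz)=e^{vb(g,\xi)}\,\psi_{g^{-1}\xi}(z) \;.
\end{equation}
In the same way the reflected walk provides $\check f$ and $\check\psi_\zeta$. Define
$$
\beta(\zeta,\xi)=\sup_{x\in G}\bigl(\check b(x,\zeta)+b(x,\xi)\bigr)\ge0 \;.
$$

\begin{prp} \label{prp:naim}
There is $c>0$ such that almost everywhere
$$
\check f(\zeta)\,f(\xi)\,\Theta(\zeta,\xi)=c\,e^{v\beta(\zeta,\xi)}\in c\Lambda \;.
$$
The functions $f$ and $\check f$ are essentially bounded.
\end{prp}

\begin{proof}
We have
$$
\beta(\zeta,\xi)=\check b(g,\zeta)+b(g,\xi)+\beta(g^{-1}\zeta,g^{-1}\xi) \;.
$$
If $t(\zeta)\le-20\ka$ and $t(\xi)\ge20\ka$, then $\beta(\zeta,\xi)\le2\ka$, by the triangle inequality and Lemma~\ref{lem:geo}(b). So $\beta$ is finite almost everywhere, with values in $\frac1q\ZZ$. By \eqref{eq:naim}, the function $\check f\,f\,\Theta\,e^{-v\beta}$ is $G$-invariant. It is then constant, because $T$ is ergodic.

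The paths that visit $e$ for the first time at time 0 form a wandering set of the shift. Let $\pi>0$ be the probability that the reflected walk never returns to $e$. Decomposing this walk at its last visit to $e$ shows that the event of no return is independent of $\xi_-$. Hence $J\ge\pi\,\check\nu\times\nu$, that is, $\Theta\ge\pi$, and
$$
\check f(\zeta)f(\xi)\le Ce^{v\beta(\zeta,\xi)} \;.
$$
For each $a\in E$ choose a set of positive measure of points $\zeta$ with $t(a^{-1}\zeta)\le-20\ka$, on which $\check f$ is bounded away from zero. For $\zeta$ in this set and $t(a^{-1}\xi)\ge20\ka$ we have $\beta(\zeta,\xi)\le2|a|+2\ka$. By \eqref{eq:E}, $f$ is essentially bounded. The argument for $\check f$ is symmetric.
\end{proof}

\subsection{A pairing with discrete values}

\begin{prp} \label{prp:pair}
There are functions $w\ge0$ and $p>0$ on $G$ with $0<\sum_z w(z)p(z)<\infty$, and an invariant set $\Xi\subset B$ of full measure, such that the pairing
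$$
\langle g,\chi\rangle=\sum_z w(z)\chi(gz)
$$
and the functions $\psi_\xi$, $\xi\in\Xi$, have the following properties.

{\rm (a)} $\psi_\xi(x)\asymp e^{vb(x,\xi)}$ for all $x\in G$.

{\rm (b)} If $t(g^{-1}\xi)\ge20\ka$, then $\psi_\xi(gz)\le Cp(z)\psi_\xi(g)$ for all $z\in G$, and $\langle g,\psi_\xi\rangle\in\Lambda$.
\end{prp}

\begin{proof}
(I) \emph{First entrance decomposition.} Let $H=\{z\in G:t(z)\ge0\}$. Consider the paths whose ends satisfy $t(\zeta)\le-20\ka$ and $t(\xi)\ge20\ka$. They start outside $H$ and end in $H$, so that those of them which enter $H$ for the first time at time 0 form a fundamental domain of the shift. Given $y_0=z$, the past and the future are independent. Therefore, for almost all such $\zeta$ and $\xi$,
$$
\Theta(\zeta,\xi)=\sum_{z\in H}k(z,\zeta)\,K(z,\xi) \;.
$$
Here $k(z,\cdot)\,\check\nu$ is the law of the end of the reflected walk issued from $z$, restricted to the event that this walk never returns to $H$. Keeping only the constraint on its first step, we get
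\begin{equation} \label{eq:k}
k(z,\zeta)\le\sum_{g:\,zg^{-1}\notin H}\mu(g)\,\check K(zg^{-1},\zeta) \;.
\end{equation}
Fix a generic $\zeta$ with $t(\zeta)\le-20\ka$. Put $w(z)=c^{-1}\check f(\zeta)k(z,\zeta)$ for $z\in H$, and $w=0$ outside $H$. By Proposition~\ref{prp:naim},
\begin{equation} \label{eq:one}
\langle e,\psi_\xi\rangle=e^{v\beta(\zeta,\xi)}\in\Lambda\cap[1,\infty)\qquad\text{for almost all $\xi$ with } t(\xi)\ge20\ka \;.
\end{equation}

(II) \emph{Summability.} Let $t(\xi)\ge20\ka$. By Lemma~\ref{lem:geo}(b), $b(y,\xi)\le-|y|+4\ka$ for all $y\notin H$. Since $b$ is 1-Lipschitz and $f$ is bounded,
\begin{equation} \label{eq:p}
\psi_\xi(z)\le Cp(z)\;,\qquad\text{where}\quad p(z)=\inf_{y\notin H}e^{v(d(y,z)-|y|)}\ge e^{-v|z|} \;.
\end{equation}
In the same way $\check b(z,\zeta)\le-|z|+4\ka$ for $z\in H$, so that $\check\psi_\zeta(zg^{-1})\le Ce^{v(|g|-|z|)}$. Insert this into \eqref{eq:k}, and estimate $p(z)$ by taking $y=zg^{-1}$. With the Cauchy--Schwarz inequality we obtain
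$$
\begin{aligned}
\sum_z w(z)p(z)&\le C\sum_g\mu(g)e^{2v|g|}\sum_z e^{-v|z|}e^{-v|zg^{-1}|}\\
&\le C\sum_g\mu(g)e^{2v|g|}\sum_z e^{-2v|z|} \;.
\end{aligned}
$$
This is finite by \eqref{eq:c} and because $2v>v$.

\smallskip

(III) \emph{A lower bound for $f$.} By \eqref{eq:p} and (II), there is $R$, independent of $\xi$, such that the terms with $|z|>R$ contribute at most $\frac12$ to the sum \eqref{eq:one}. By the Harnack inequality, the other terms contribute at most $Cf(\xi)$, as $f(\xi)=\psi_\xi(e)$. Thus, $f$ is bounded away from zero on $\{t\ge20\ka\}$. The Harnack inequality also gives $f(\xi)\asymp f(a^{-1}\xi)$ for $a\in E$, so that $f\asymp1$ almost everywhere by \eqref{eq:E}. This is (a). Now (b) follows from (a), \eqref{eq:equi}, \eqref{eq:one} and \eqref{eq:p}.
\end{proof}

Under the assumption of (b) we have
\begin{equation} \label{eq:size}
\langle g,\psi_\xi\rangle\asymp\psi_\xi(g) \;,
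\end{equation}
where the lower bound comes from the Harnack inequality and $w\not\equiv0$.

By (a), $\psi_\xi(e)\asymp1$ and $\psi_\xi(xg)\le Ce^{v|g|}\psi_\xi(x)$. In view of \eqref{eq:c}, any sequence of the functions $\psi_\xi$, $\xi\in\Xi$, has a subsequence that converges pointwise to a positive harmonic function. We call these limits \textsf{arithmetic}.

\subsection{Rigidity of arithmetic functions}

\begin{prp} \label{prp:rig}
If the ratio of two arithmetic functions is bounded away from zero and infinity, then it is constant.
\end{prp}

\begin{proof}
Let $\psi=\lim\psi_{\xi_j}$ and $\psi'=\lim\psi_{\xi'_j}$ be the two functions. Put
$$
\tau=\inf\psi/\psi'>0\;,\qquad \chi=\psi-\tau\psi'\ge0 \;.
$$
Suppose that $\chi\not\equiv0$, so that $\chi>0$ everywhere. Choose $y_k\in G$ with $\chi(y_k)/\psi'(y_k)\to0$.

By \eqref{eq:E}, for each $k$ there is $g_k\in y_kE$ such that $t(g_k^{-1}\xi_j)\ge20\ka$ and $t(g_k^{-1}\xi'_j)\ge20\ka$ for infinitely many $j$. By dominated convergence, Proposition~\ref{prp:pair}(b) and \eqref{eq:size} hold at $g_k$ for $\psi$ and $\psi'$ as well. In particular,
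$$
\tau+\frac{\langle g_k,\chi\rangle}{\langle g_k,\psi'\rangle}=\frac{\langle g_k,\psi\rangle}{\langle g_k,\psi'\rangle}\in\Lambda \;.
$$

By the Harnack inequality, $\chi(g_kz)/\psi'(g_k)\to0$ for every $z$. These ratios are bounded by a constant multiple of $p(z)$, since $\chi\le\psi$ and $\psi/\psi'$ is bounded. By dominated convergence and \eqref{eq:size}, the positive numbers $\langle g_k,\chi\rangle/\langle g_k,\psi'\rangle$ tend to zero. So $\tau>0$ is a limit of strictly larger elements of $\Lambda$, which is impossible.
\end{proof}

\subsection{The bottleneck property}

By \textsc{Manning}'s criterion \cite[Theorem 4.6]{Man}, a geodesic space is quasi-isometric to a tree provided there is a constant $\Delta$ such that any two points have a midpoint which is within $\Delta$ of every path joining them. A finitely generated group quasi-isometric to a tree is virtually free, see \cite{DK}.

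\begin{thm} \label{thm:free}
Under condition \eqref{eq:c} the group $G$ is virtually free.
\end{thm}

\begin{proof}
Suppose not. Then for every $j$ there is a geodesic segment through $e$ whose endpoints are joined by an edge path $P_j$ that avoids the ball of radius $j$ centred at $e$. Fix a large integer $R$. \emph{The constants below do not depend on $R$ or $j$.} Let $m_-$ and $m_+$ be the two vertices of the segment at distance $R$ from $e$. Passing to a subsequence, we may assume that they do not depend on $j$.

\smallskip

(I) \emph{Two reference points.} Choose $g_\pm\in m_\pm E$ with $t(g_\pm^{-1}m_\mp)\ge25\ka$. Put
$$
\theta(y)=d(y,m_-)-d(y,m_+) \;.
$$
Along $P_j$ this function goes from $-2R$ to $2R$ in steps of size at most 2.

If $t(g_+^{-1}y)\le23\ka$, then $[y,m_-]$ passes within $\ka$ of $g_+\ga(24\ka)$, hence within a bounded distance of $m_+$, and therefore $\theta(y)\ge2R-C$. In the same way, $t(g_-^{-1}y)\le23\ka$ implies $\theta(y)\le-2R+C$. So $P_j$ has a subpath $P'_j$ along which
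\begin{equation} \label{eq:sub}
t(g_\pm^{-1}y)>23\ka \;,
\end{equation}
and at whose ends $\theta$ equals $-2R+O(1)$ and $2R+O(1)$.

\smallskip

(II) \emph{Attaching boundary points.} Fix a generic sample path $(x_n)_{n\ge0}$ whose end $\xi_0\in\Xi$ satisfies $t(\xi_0)\ge20\ka$. For a vertex $y\in P'_j$ choose $a\in E$ with $t((ya)^{-1}o)\le-25\ka$, and put $\xi(y)=ya\xi_0$ and $z_n=yax_n$.

Fix $x\in X$, and let $j$ be large. By \eqref{eq:far}, $t((ya)^{-1}x)<-23\ka$ for all $y\in P'_j$. Hence $[x,z_n]$ passes within $\ka$ of $ya$ when $n$ is large, and
\begin{equation} \label{eq:add}
d(x,z_n)=d(x,y)+d(y,z_n)+O(1) \;,
\end{equation}
with a constant independent of $x$. By Proposition~\ref{prp:pair}(a), for each $x\in G$ and all large $j$,
\begin{equation} \label{eq:horo}
\psi_{\xi(y)}(x)\asymp e^{v(|y|-d(x,y))}\qquad\forall\,y\in P'_j \;.
\end{equation}

Moreover, $t(g_\pm^{-1}\xi(y))\ge20\ka$ for large $j$. Otherwise, by \eqref{eq:sub}, the geodesics $[y,z_n]$ with large $n$ would pass within $\ka$ of the point $x=g_\pm\ga(22\ka)$. Together with \eqref{eq:add} this would give $d(x,y)=O(1)$, whereas $|y|>j$.

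\smallskip

(III) \emph{A jump.} By Proposition~\ref{prp:pair}(b), \eqref{eq:size} and \eqref{eq:horo}, for large $j$ and $y\in P'_j$ the ratio
$$
\rho(y)=\frac{\langle g_+,\psi_{\xi(y)}\rangle}{\langle g_-,\psi_{\xi(y)}\rangle}
$$
belongs to $\Lambda$ and satisfies $\rho(y)\asymp e^{v\theta(y)}$. If $R$ was chosen large enough, then $\rho$ takes different values at the two ends of $P'_j$. Consequently, there are adjacent vertices $y_j,y'_j\in P'_j$ with
$$
|\log\rho(y_j)-\log\rho(y'_j)|\ge v/q \;.
$$

Pass to a subsequence along which $\psi_{\xi(y_j)}\to\psi$ and $\psi_{\xi(y'_j)}\to\psi'$. By Proposition~\ref{prp:pair}(b), the pairings with $g_\pm$ converge too, so that
$$
\frac{\langle g_+,\psi\rangle}{\langle g_-,\psi\rangle}\ne\frac{\langle g_+,\psi'\rangle}{\langle g_-,\psi'\rangle} \;.
$$
On the other hand, $d(y_j,y'_j)=1$, and \eqref{eq:horo} shows that $\psi\asymp\psi'$ on all of $G$. By Proposition~\ref{prp:rig}, the functions $\psi$ and $\psi'$ are proportional. This contradiction completes the proof.
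\end{proof}

\end{document}
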